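# Transfers for Whitehead groups beyond the classical types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Voevodsky transfers on the sheaf of R-equivalence classes of every simply connected classical group over any field. In characteristic ≠ 2 we do the same for isotropic exceptional groups, outside two Tits indices. We show that the resulting sheaves can be nonzero in types $E_7$ and $E_8$, so the Kneser–Tits conjecture fails in these types. Finally, we disprove the norm principle in type $D_4$. Hence transfers do not exist on $\pi_0^{\mathbb A^1}$ of an arbitrary reductive group.

## 1. Results

Let $G$ be a simply connected, absolutely almost simple group over a field $k$. For a field $F\supset k$ put $W(F)=G(F)/R$. If $G$ is isotropic, this is the Whitehead group $K_1^G(F)$.

**Previous work.** Stavrova [St], building on the norm maps of Chernousov–Merkurjev [CM98], proved that $K^G_{1,\mathrm{Nis}}$ is abelian, is $\mathbb A^1$-invariant and has oriented weak transfers for affine varieties. She assumed that $G$ has $k$-rank at least 2 and is of type $A$, or of type $D$ with $\operatorname{char}k\ne2$. Homotopy and birational invariance have since been proved much more generally [AHW, BHS, GS].

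Voevodsky transfers are known for R-equivalence on tori [Ka]. For inner type $A$ and for spinor groups they can be extracted from descriptions of $W$ by $K$-cohomology (see [CM01]). Hogadi–Sawant [HS] construct them on $\pi_0^{\mathbb A^1}$ of quasi-split groups over perfect fields, and ask whether they exist for all reductive groups.

**Theorem A.** *Assume one of the following.*

1. *$G$ is of type $A$, $B$, $C$ or non-trialitarian $D$. There is no condition on $k$ or on the $k$-rank.*
2. *$\operatorname{char}k\neq2$, the group $G$ is isotropic, its Tits index is not $E_{8,1}^{133}$, and its Tits algebras are trivial if the index is $E_{7,1}^{66}$.*

*Then $X\mapsto W(k(X))$, for connected smooth $X$, extends to an $\mathbb A^1$-invariant Nisnevich sheaf $\mathcal W$ of abelian groups with Voevodsky transfers. If $G$ is isotropic, then $\mathcal W=K^G_{1,\mathrm{Nis}}$.*

Transposed graphs of finite flat maps give oriented weak transfers, so Theorem A contains Stavrova's theorem. The two excluded cases, and the exceptional groups in characteristic 2, are not settled here.

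The exceptional part of Theorem A would be empty if exceptional Whitehead groups always vanished. They vanish for many indices [Gi09, PTW, ACP, Th] and over fields of dimension at most 2 [Če]. To my knowledge no nonzero example was known.

**Theorem B.** *There are simply connected groups with $K_1^G(F)\neq1$ and trivial Tits algebras:*

1. *of index $E_{7,1}^{66}$, over $F=\mathbb C(x_0,\dots,x_5)$;*
2. *of index $E_{8,1}^{91}$, over $F=\mathbb C(\lambda,w_1,w_2,w_3)((x_1))((x_2))((x_3))$.*

The *norm principle* for a homomorphism $\mu:H\to T$ from a reductive group to a torus asserts that $N_{E/F}\,\mu(H(E))\subset\mu(H(F))$. It holds when $H$ has no factor of type $D_n$ ($n\ge4$), $E_6$ or $E_7$ [BM]. Scavia [Sc] recently added the factors $\mathrm{Spin}(q)$ for quadratic forms $q$ in characteristic ≠ 2. It was expected to hold in general [HS].

**Theorem C.** *Over $F=\mathbb C(a,b,w)((t))((s))$ there is a reductive group $H$, with simply connected derived group of inner type $D_4$, for which the norm principle fails for a quadratic extension. The sheaf of groups $\pi_0^{\mathbb A^1}(H)$ does not admit transfers.*

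## 2. Tools and the sheaf $\mathcal W$

If $k$ is finite, then $G$ is quasi-split and the sheaves in Theorem A are trivial. We assume that $k$ is infinite.

For a local ring $A$, let $O_A$ be the localization of $A[t]$ at the polynomials whose values at $0$ and $1$ are units. For a group $H$, put $RH(A)=\{h(1):h\in H(O_A),\ h(0)=1\}$. We call $H$ *R-trivial* if $RH(F)=H(F)$ for all fields $F\supset k$. Rational groups are R-trivial.

We use the following results.

- **(F1)** If $G$ is isotropic, with opposite proper parabolics having unipotent radicals $U^\pm$, then $RG(F)=\langle U^+(F),U^-(F)\rangle$ [Gi09, Thm 7.2].
- **(F2)** Let $A$ be a henselian regular local ring containing a field, with residue field $\kappa$ and fraction field $K$. For reductive $H$, the maps $H(\kappa)/R\leftarrow H(A)/R\to H(K)/R$ are bijective [GS].
- **(F3)** Over a regular semilocal domain containing an infinite field, a generically trivial torsor under a reductive group is trivial [FP].
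- **(F4)** A torsor on $\mathbb A^1_F$ under a reductive $F$-group that becomes trivial on $\mathbb A^1_{F_{\rm sep}}$ is constant [RR].
- **(F5)** On a smooth variety, the gcd of the degrees of the closed points equals the gcd of the degrees of the separable closed points [GLL, Thm 9.2].
- **(F6)** If $M$ is a Levi subgroup of a parabolic of $H$, and $S\subset M$ is a central quasi-trivial torus, then $H(F)/R=M(F)/R=(M/S)(F)/R$ [GS, §§2.2, 3.3].
- **(F7)** The variety of maximal tori of a reductive group is rational, and the group is birational to its generic maximal torus [SGA3, XIII 3.1, XIV 6.1].

For smooth $X$, define $\mathcal W(X)$ as the group of families $(w_x)\in\prod_{x\in X}W(\kappa(x))$ that are, Nisnevich-locally, the values of a morphism to $G$. This is a Nisnevich sheaf of groups. The next lemma is essentially contained in [GS].

**Lemma 1.** *The stalk of $\mathcal W$ at $x$ is $W(\kappa(x))$, and $\mathcal W(X)=W(k(X))$ for connected $X$. The sheaf $\mathcal W$ is $\mathbb A^1$-invariant. It equals $K^G_{1,\mathrm{Nis}}$ if $G$ is isotropic.*

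*Proof.* The functor $W$ commutes with filtered unions of fields. So by (F2), a morphism to $G$ is R-trivial at $x$ if and only if it is R-trivial at the generic point of some connected Nisnevich neighbourhood of $x$. It follows that $\mathcal W(X)\to W(k(X))$ is injective, and then that the stalk injects into $W(\kappa(x))$. The latter map is onto by Hensel's lemma.

By (F2), each $w\in W(k(X))$ is represented by a morphism on a Nisnevich neighbourhood of any given point. These local sections glue, by the injectivity just proved.

Any $g(u)\in G(F(u))$ is R-equivalent to a specialization $g(u_0)$, through $g(u_0+t(u-u_0))$. Thus $\mathcal W(X)\to\mathcal W(X\times\mathbb A^1)$ is onto. The zero section shows that it is injective.

Now let $G$ be isotropic. Every torus is the quotient of a quasi-trivial torus by a torus. So (F7) gives a generically smooth rational map $\pi:\mathbb A^N\dashrightarrow G$, and we may assume $\pi(0)=1$. Its generic value is R-trivial. By (F1), $\pi$ factors rationally through a product map $(U^+\times U^-)^n\to G$. This product map is therefore smooth at some $k$-point.

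For a henselian local $k$-algebra $A$, Hensel's lemma now shows that $\langle U^\pm(A)\rangle$ contains $\ker(G(A)\to G(\kappa))$. By (F1), $K_1^G(A)=W(\kappa)$. Hence $K^G_{1,\mathrm{Nis}}\to\mathcal W$ is bijective on stalks. ∎

## 3. A criterion for transfers

Fix an exact sequence
$$1\to G\to H\xrightarrow{\ \mu\ }T\to1\tag{1}$$
with $H$ reductive and $T$ a torus. We need the Gille–Merkurjev norm principle [Gi97a, Me96a] without restrictions on the characteristic or on separability. The proof follows their method.

**Lemma 2.** *For every finite extension $E/F$ of fields over $k$, we have $N_{E/F}\,\mu(RH(E))\subset\mu(H(F))$.*

*Proof.* Let $D(F)\subset T(F)$ be generated by the elements $N_{L/F}(\mu\varphi(a))$, where $L/F$ is finite, $\varphi$ is a cocharacter of $H_L$, and $a\in L^\times$. Clearly $N_{E/F}D(E)\subset D(F)$. So it suffices to prove
$$\mu(RH(F))\subset D(F)\subset\mu(H(F)).$$

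Let $x\in\mathbb A^1_F$ be a closed point, with completed local ring $O$ and fraction field $K$. There is a valuation map $v_x:T(K)\to\operatorname{Hom}_{\kappa(x)}(\mathbb G_m,T)$ with kernel $T(O)$. The Iwasawa decomposition reads $H(K)=H(O)S(K)U(K)$, with $S$ a maximal split $O$-torus and $U$ unipotent. Also, cocharacters lift from $\kappa(x)$ to $O$. Hence
$$v_x(\mu(H(K)))=\{\mu\varphi:\varphi\in\operatorname{Hom}_{\kappa(x)}(\mathbb G_m,H)\}.\tag{2}$$
For $x\ne0,1$ with coordinate $t_x\in\kappa(x)$, put
$$f_{x,\varphi}=N_{\kappa(x)(t)/F(t)}\big(\mu\varphi(1-t/t_x)\big).$$
This function is regular on $\mathbb A^1\setminus\{x\}$, equals 1 at 0, and has valuation $\mu\varphi$ at $x$.

Let $h\in H(O_F)$ with $h(0)=1$. By (2) and the equality $T(F[t])=T(F)$, the function $\mu(h)$ is a product of functions $f_{x,\varphi}$. Evaluating at 1 gives the first inclusion.

For the second inclusion, take a generator $N_{L/F}(\mu\varphi(a))$ with $a\ne 1$.

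*Case $L=F(a)$.* Choose $x$ with $t_x=1/(1-a)$, so that the generator is $f_{x,\varphi}(1)$. By (2), the $G$-torsor $\mu^{-1}(f_{x,\varphi})$ on $\mathbb A^1\setminus\{x\}$ extends over $O$, hence over $\mathbb A^1_F$ by patching. Over $F_{\rm sep}$ it is generically trivial, because a maximal torus of $H$ maps onto $T$ with kernel a split torus. Over $F_{\rm sep}$ it therefore reduces to a Borel subgroup, and so is trivial. By (F4) the torsor is constant. Its fibre at 0 is trivial, so its fibre at 1 is trivial, as required.

*Case $L/F$ simple.* The primitive elements form a nonempty Zariski open subset of the $F$-space $L$. So $a$ is a quotient of two of them, and the first case applies.

*General case.* Let $Y$ be the connected component of the smooth $F$-scheme $\underline{\operatorname{Hom}}(\mathbb G_m,H)$ that contains $\varphi$. Its field of constants $F'\subset L$ is separable over $F$, and $\psi=\mu\varphi$ is defined over $F'$. Put $F_1=F'(a)$. By (F5), $Y\times_{F'}F_1$ has points over finite separable extensions $L_i/F_1$ with $\sum n_i[L_i:F_1]=[L:F_1]$ for some integers $n_i$. Then
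$$N_{L/F}\,\psi(a)=\prod_i N_{L_i/F}(\psi(a))^{n_i}.$$
Over each $L_i$ the cocharacter $\psi$ lifts to $H$. Each $L_i$ is separable over $F(a)$, hence simple over $F$. So the second case applies. ∎

**Proposition 3.** *If $H$ in (1) is R-trivial, then $\mathcal W$ is an abelian sheaf with transfers.*

*Proof.* We present $\mathcal W$ by loops in $T$.

*Step 1: fields.* Put
$$\Lambda(F)=\{f\in T(O_F): f(0)=f(1)=1,\ f\in\mu(H(F(t)))\}.$$
By (F3), each $f\in\Lambda(F)$ is $\mu(h)$ with $h\in H(O_F)$, and we may arrange $h(0)=1$. Set $\partial f=[h(1)]\in W(F)$.

Two choices of $h$ differ by a path in $G$ starting at 1. So $\partial$ is a well-defined homomorphism, natural in $F$. It is onto because $H$ is R-trivial. In particular $W(F)$ is abelian. The kernel is
$$\Lambda_0(F)=\{\mu(h):h\in H(O_F),\ h(0)=h(1)=1\}.$$

*Step 2: norms.* Let $E/F$ be finite. Lemma 2 for $E(t)/F(t)$ gives $N_{E/F}\Lambda(E)\subset\Lambda(F)$.

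To treat $\Lambda_0$ we use an idea of [CM98]. The Weil restriction $H'=R_{E/F}(H_E)$ is smooth and geometrically connected. By Lemma 2, the morphism $N_{E/F}\circ\mu:H'\to T$ lifts to $H$ at the generic point. By (F3) it has a lift $\eta$ defined near 1, and we may arrange $\eta(1)=1$. If $h\in H(O_E)=H'(O_F)$ has both endpoints equal to 1, then so does $\eta(h)$, and $\mu(\eta(h))=N_{E/F}\,\mu(h)$. Thus $N_{E/F}\Lambda_0(E)\subset\Lambda_0(F)$.

*Step 3: correspondences.* The torus $T$ is a presheaf with transfers, by Galois descent from $\mathbb G_m$. Let $\mathcal T(X)$ be the group of germs along $X\times\{0,1\}$ of maps $X\times\mathbb A^1\dashrightarrow T$ that are defined and equal to 1 there. A finite correspondence is finite over its source. So $\alpha\in\operatorname{Cor}(X,Y)$ acts on these germs through $\alpha\times\mathrm{id}$, and $\mathcal T$ is a presheaf with transfers.

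If the fibre cycle of $\alpha$ at $x\in X$ is $\sum m_z[z]$, then
$$(\alpha^*f)_x=\prod_z N_{\kappa(z)/\kappa(x)}(f_z)^{m_z}.\tag{3}$$
Define $\Lambda_0(X)\subset\Lambda(X)\subset\mathcal T(X)$ by requiring $f_x\in\Lambda_0(\kappa(x))$, respectively $f_x\in\Lambda(\kappa(x))$, for all $x\in X$. By Step 2 and (3), both are subpresheaves with transfers.

*Step 4: comparison.* Let $f\in\Lambda(X)$ and $x\in X$. By (F3), $f$ lifts to $H$ near $(x,0)$ and $(x,1)$. So the family $(\partial f_y)_y$ is a section of $\mathcal W$. We obtain a morphism $\partial:\Lambda\to\mathcal W$ with kernel $\Lambda_0$.

For $A=\mathcal O^h_{X,x}$, (F2) gives $G(A)\subset RH(A)$, so $\partial$ is onto on stalks. Hence $\mathcal W=(\Lambda/\Lambda_0)_{\rm Nis}$. The Nisnevich sheafification of a presheaf with transfers has transfers [MVW, Thm 13.1]. ∎

Proposition 3 applies whenever the adjoint group $G^{\rm ad}$ is R-trivial. Indeed, embed the centre $Z$ of $G$ in a quasi-trivial torus $S$ and take $H=(G\times S)/Z$. Then $H/S=G^{\rm ad}$, so $H$ is R-trivial by (F6).

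## 4. Proof of Theorem A

### Classical groups

Consider a form of $\mathrm{GL}_n$, $\mathrm{Sp}_{2n}$ or $\mathrm{SO}_n$. The character lattice of any maximal torus has a basis that the Galois group permutes up to sign. Such a torus is a product of Weil restrictions of one-dimensional tori, so it is rational. By (F7) these groups are rational in every characteristic.

In type $A$ take $H=\mathrm{GL}_1(B)$ or $\mathrm U(B,\tau)$. In type $C$ take $H=G$. In types $B$ and $D$ take $H=(G\times\mathbb G_m)/\mu_2$, where $\mu_2=\ker(G\to \mathrm{SO})$. In each case $H$ is R-trivial. Lemma 1 and Proposition 3 prove part 1.

### Multipliers

Now let $\operatorname{char}k\ne2$. For a quadratic form $q$ of even dimension, let $\operatorname{Mult}(q)$ be its group of similarity factors. Let $\operatorname{Hyp}(q)$ be generated by the norms from finite extensions over which $q$ is hyperbolic. Use the same notation for an algebra $(B,\tau)$ with unitary involution and centre $K$. Merkurjev [Me96b, Thm 1] proved that the multiplier induces isomorphisms
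$$\mathrm{PGO}^+(q)(F)/R\cong\frac{\operatorname{Mult}(q)}{F^{\times2}\operatorname{Hyp}(q)},\qquad \mathrm{PGU}(B,\tau)(F)/R\cong\frac{\operatorname{Mult}(B,\tau)}{N(K^\times)\operatorname{Hyp}(B,\tau)}.\tag{4}$$

We also use four classical facts (see [EKM, PTW]).

- An anisotropic form in $I^3$ of dimension less than 12 has dimension 0 or 8.
- A nonzero anisotropic even-dimensional form with multiplier $\lambda$ has a subform $c\langle1,-d\rangle$ with $(\lambda,d)=0$ in the Brauer group.
- For a quaternion algebra $Q$, the condition $(\lambda)\cup[Q]=0$ means that $\lambda$ is a reduced norm.
- *Biquadratic lemma:* an element that is a norm from $F(\sqrt d)$ and from $F(\sqrt{d'})$ is a square times a norm from $F(\sqrt d,\sqrt{d'})$.

Case (a) of the next lemma is due to Parimala–Tignol–Weiss [PTW].

**Lemma 4.** *The group $\mathrm{PGO}^+(q)$ is R-trivial in each of these cases:*

- *(a) $q\in I^3$ and $\dim q\le12$;*
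- *(b) $q\in I^2$, $\dim q=10$, and the Clifford invariant of $q$ is the class of a quaternion algebra $Q$;*
- *(c) $\dim q=8$, and $q$ lies in $I^3$ over its discriminant field.*

*Proof.* The hypotheses persist over any extension $F$. Let $\lambda\in\operatorname{Mult}(q_F)$. We may assume that $q_F$ is not hyperbolic.

There is $d\in F^\times$ with $(\lambda,d)=0$ such that, over $K=F(\sqrt d)$, the form $q$ lies in $I^3$ and has anisotropic part of dimension at most 8. In case (a), take $d$ from a binary subform of $q_{\rm an}$ as above. In case (b), the Arason invariant of the hyperbolic form $\langle1,-\lambda\rangle\otimes q$ is $(\lambda)\cup[Q]$. So $\lambda$ is a norm from a field $K$ of degree at most 2 that splits $Q$. In case (c), take $d=\operatorname{disc}q$.

Write $q_{\rm an}=\langle1,-d\rangle\otimes r\perp q'$ with $q'_K$ anisotropic. Then $\lambda\in\operatorname{Mult}(q')$. If $q'=0$, then $\lambda\in\operatorname{Hyp}(q)$. Otherwise $q'$ has a subform $c\langle1,-d'\rangle$ with $(\lambda,d')=0$, and $q$ is hyperbolic over $K(\sqrt{d'})$. The biquadratic lemma and (4) finish the proof. ∎

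**Lemma 5.** *If $\deg B=6$ and the discriminant algebra of $(B,\tau)$ is split, then $\mathrm{PGU}(B,\tau)$ is R-trivial.*

*Proof.* Work over an extension $F$. If the centre $K$ is split, the group is rational. Otherwise the hypothesis gives $3[B]=0$, so $B$ is split by an extension $F'/F$ of odd degree.

Over $F'$, the involution $\tau$ is adjoint to a hermitian form whose trace form $q$ has dimension 12 and lies in $I^3$ [KMRT, (10.35)]. Every $\lambda\in\operatorname{Mult}(B,\tau)$ is a multiplier of $q$, so $\lambda\in F'^{\times2}\operatorname{Hyp}(q)$ by Lemma 4. A field over which $q$ is hyperbolic either contains $K$ or makes $\tau$ hyperbolic. Taking norms gives $\lambda^{[F':F]}\in N(K^\times)\operatorname{Hyp}(B,\tau)$. This group contains the squares, so it contains $\lambda$. ∎

### Exceptional groups

Groups of index $E_{7,1}^{78}$ or $E_{8,2}^{78}$ are R-trivial [ACP, Th], and isotropic groups of type $G_2$ are split. By Tits' tables [Ti], every other exceptional group in part 2 has a parabolic from the following list. We use Bourbaki's numbering and write $M$ for a Levi subgroup.

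| Type | Circled vertices | Derived group of $M$ | Representations defined over $k$ |
|---|---|---|---|
| ${}^{3,6}D_4$ | 2 | type $A_1^3$ | |
| $F_4$ | 4 | type $B_3$ | |
| ${}^1E_6$ | 2 | inner type $A_5$ | |
| ${}^1E_6$ | 1 | $\mathrm{Spin}_{10}$, as in Lemma 4(a) | $16$ |
| ${}^2E_6$ | 1, 6 | $\mathrm{Spin}_8$, as in Lemma 4(c) | $8$, $8_+\oplus8_-$ |
| ${}^2E_6$ | 2 | $\mathrm{SU}(B,\tau)$, as in Lemma 5 | $20$ |
| $E_7$ | 6 | $\mathrm{Spin}_{10}\times\mathrm{SL}_1(Q)$, as in Lemma 4(b) | $10$, $16\otimes2$ |
| $E_7$, trivial Tits algebras | 1 | $\mathrm{Spin}_{12}$, as in Lemma 4(a) | $12$, $32$ |
| $E_8$ | 1 | $\mathrm{Spin}(q)$, $\dim q=14$, $q\in I^3$ | $14$, $64$ |

The last column lists graded pieces of $\operatorname{Lie}G$ or, in the second $E_7$ row, of the 56-dimensional representation. Their Tits algebras are trivial, which gives the conditions in the third column.

The centre of a Levi subgroup of $G^{\rm ad}$ is a quasi-trivial torus. So $G^{\rm ad}(F)/R=M^{\rm ad}(F)/R$ by (F6). In the first three rows $M^{\rm ad}$ is rational. In the next five it is R-trivial by Lemmas 4 and 5. Proposition 3 settles these rows.

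In the last row $G=G^{\rm ad}$, so (F6) and (4) give, naturally in $F$,
$$W(F)=\operatorname{Mult}(q_F)/F^{\times2}\operatorname{Hyp}(q_F).\tag{5}$$
Let $\mathcal M_0\subset\mathcal M\subset\mathbb G_m$ consist of the units whose values at all points lie in the denominator, respectively the numerator, of (5). The numerator is stable under finite norms by Scharlau's norm principle, and the denominator is stable by its definition. As in (3), both are subpresheaves with transfers.

Over a henselian local ring, a section of $\mathcal M$ is the multiplier of a proper similitude, by Hensel's lemma. The image of this similitude in $\mathrm{PGO}^+(q)=M/\mathbb G_m$ lifts to $M$. Thus (5) defines a morphism $\mathcal M\to\mathcal W$ with kernel $\mathcal M_0$. It is onto on stalks, since similitudes lift from the residue field. Hence $\mathcal W=(\mathcal M/\mathcal M_0)_{\rm Nis}$ has transfers. This proves Theorem A. ∎

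**Corollary 6.** *If $\operatorname{char}k\ne2$, then $\mathcal W=0$ for every isotropic $G$ of type $E_6$, including the index ${}^2E_{6,1}^{35}$.*

*Proof.* The morphism $g\mapsto g^3$ factors through the R-trivial group $G^{\rm ad}$, so $3W=0$. For isotropic inner forms, $W=0$ is known [Gi09, §8]. Restriction to a quadratic extension followed by transfer then gives $2W=0$. ∎

## 5. Proof of Theorem B

We use monomial valuations. A weight $\omega\in\mathbb R^n$ defines a valuation on rational functions in $z_1,\dots,z_n$, and a multiplicative initial form $\operatorname{in}_\omega$.

Fix finitely many rational functions. There are finitely many *walls* $e^\perp$, with $e\in\mathbb Z^n$ primitive, such that on each complementary chamber the initial forms are fixed monomials. At a general point of the wall $e^\perp$, each initial form is a monomial times a rational function of $\zeta=z^e$. Its leading terms at $\zeta=0$ and $\zeta=\infty$ are the initial forms in the two adjacent chambers. Any two chambers are connected by a sequence of such wall crossings.

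### Type $E_7$

Let $F=\mathbb C(x_0,\dots,x_5)$ and
$$q=\langle1,x_0\rangle\otimes\langle x_1,\dots,x_5,\ x_1\cdots x_5\rangle .$$
This form is anisotropic and lies in $I^3$. Twisting split simply connected $E_7$ by a corresponding $\mathrm{Spin}_{12}$-torsor gives a group $G$ of index $E_{7,1}^{66}$ with trivial Tits algebras.

The central $\mathbb G_m$ of its Levi subgroup $M$ is the highest coroot. It meets $\mathrm{Spin}(q)$ in the subgroup generated by $\alpha_3^\vee(-1)\alpha_5^\vee(-1)\alpha_7^\vee(-1)$. So $M/\mathbb G_m$ is a half-spin group of $q$. By (F1) and (F6), it suffices to find an $F$-point of this group that is not R-trivial.

Put $y_j=\sqrt{x_j}$ and $\mathcal A=\operatorname{Gal}(\mathbb C(y)/F)$. Let $v_j$ be the character by which $\mathcal A$ acts on $y_j$, and put $v_6=v_1+\dots+v_5$. The twelve distinct characters $v_j,\ v_j+v_0$ ($1\le j\le6$) define a diagonal homomorphism $\mathcal A\to\mathrm{SO}_{12}(\mathbb C)$. We index an orthonormal basis $(\epsilon_v)$ by them.

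Let $\Gamma$ be the complex half-spin group, with $\mathcal A$ acting by conjugation. The $F(t)$-points of $M/\mathbb G_m$ are the $\mathcal A$-equivariant rational maps $g(y,t)$ to $\Gamma$.

Let $S\subset\Gamma$ be the maximal torus of rotations in the six planes $\langle\epsilon_{v_j},\epsilon_{v_j+v_0}\rangle$. Let $n\in\Gamma$ be the image of the Clifford product $\epsilon_{v_1}\cdots\epsilon_{v_6}$. It is $\mathcal A$-invariant because $v_1+\dots+v_6=0$, so it is an $F$-point. It acts on $S$ by inversion, so $n\notin S$.

Suppose that $n$ is R-trivial. Then there is an equivariant $g(y,t)$ equal to 1 at $t=0$ and to $n$ at $t=\infty$.

*The map $g$ is integral for every weight $\omega\in\mathbb R^7$.* By continuity, we may assume that the coordinates of $\omega$ are linearly independent over $\mathbb Q$. Lift the image of $g$ in $\mathrm{PGO}^+(q)(F(t))$ to a similitude with multiplier $m$, and write it in the basis $(\epsilon_v)$. The nonzero entries of a column transform by distinct characters of $\mathcal A$, so they have distinct valuations. Their squares sum to $m$. Hence each has valuation at least half that of $m$. So the image of $g$ in $\mathrm{PGO}^+_{12}$ is integral, and so is $g$, because $\Gamma\to\mathrm{PGO}^+_{12}$ is finite.

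Apply the wall description to the affine coordinates of $g$. Each chamber gives a reduction $g_\omega\in\Gamma(\mathbb C)^{\mathcal A}$. Chambers adjacent to $(0,\dots,0,1)$ give $1$, and chambers adjacent to $(0,\dots,0,-1)$ give $n$.

At a general point of a wall, the reduction is an equivariant rational curve with parameter $\zeta$, joining the two adjacent values. Let $\chi$ be the character of $\mathcal A$ on $\zeta$. The curve lies in the centralizer of $\ker\chi$. So the two values differ by an $\mathcal A$-invariant element of the identity component $S_\chi$ of this centralizer.

The group $S_\chi$ is the torus of rotations in the planes $\langle\epsilon_v,\epsilon_{v'}\rangle$ with $v\neq v'$ and $v+v'=\chi$. It is nontrivial in only two cases.

- If $\chi=v_0$, then $S_\chi=S$.
- If $\chi=v_i+v_j$ or $v_i+v_j+v_0$ with $1\le i<j\le 6$, there are exactly two planes. Then $S_\chi$ is a maximal torus of the subgroup $\mathrm{Spin}_4=\mathrm{SL}_2\times\mathrm{SL}_2\subset\Gamma$ on the coordinates $v_i,v_j,v_i+v_0,v_j+v_0$. The group $\mathcal A$ acts on $S_\chi$ through inversion. So the invariants form the centre of $\mathrm{Spin}_4$, which lies in $S$.

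Thus the coset $g_\omega S$ does not depend on the chamber. This gives $n\in S$, a contradiction. ∎

### Type $E_8$

Let $k=\mathbb C(\lambda,w_1,w_2,w_3)$, $d_j=w_j^2-\lambda$ and $k'=k(\sqrt{d_1},\sqrt{d_2},\sqrt{d_3})$. Put $\mathcal N=N_{k'/k}(k'^\times)$.

The biquadratic lemma is known to fail for triquadratic extensions [STW], and Gille [Gi97b] used this to construct non-rational adjoint groups. We prove the instance that we need.

**Lemma 7.** $\lambda\notin k^{\times2}\mathcal N$.

*Proof.* Put $k_1=\mathbb C(\sqrt\lambda)$ and $z_j=\sqrt{d_j}/(w_j-\sqrt\lambda)$. Then $k'(\sqrt\lambda)=k_1(z_1,z_2,z_3)$, and $\operatorname{Gal}(k'/k)$ acts by changing the signs of the $z_j$. The nontrivial automorphism over $k'$ sends $\sqrt\lambda\mapsto-\sqrt\lambda$ and $z_j\mapsto z_j^{-1}$.

Suppose $\lambda=y^2N(m)$ with $y\in k$ and $m\in k'$. For $\omega$ in a chamber, let $c_\omega$ denote the coefficient of the initial monomial, and put
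$$\rho(\omega)=c_\omega(y)\,c_\omega(m)^4 .$$
Since $c_\omega(N(m))=c_\omega(m)^8$, we have $\rho(\omega)^2=\lambda$. Since $y,m\in k'$, the element $\rho(-\omega)$ is the conjugate of $\rho(\omega)$. Hence $\rho(-\omega)=-\rho(\omega)$.

On a wall $e^\perp$, write $\operatorname{in}(m)=z^ap(\zeta)$ and $\operatorname{in}(y)=z^br(\zeta)$. Exactly four of the eight sign changes negate $\zeta$, because $e$ is primitive. So
$$\lambda=\big(z^{b+4a}\,r(\zeta)\,p(\zeta)^2p(-\zeta)^2\big)^2 .$$
The expression in brackets is therefore constant. Its leading coefficient on either side of the wall is the value of $\rho$ there. So $\rho$ is the same on all chambers, a contradiction. ∎

Let $F=k((x_1))((x_2))((x_3))$. For $v\in\mathbb F_2^3=\{0,1\}^3$, write $x^v=\prod x_j^{v_j}$ and $d^v=\prod d_j^{v_j}$. In analogy with Platonov's example for $SK_1$, put
$$q=\mathop{\perp}_{v\neq0}\ x^v\langle1,-d^v\rangle .$$
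This form has dimension 14 and is anisotropic by Springer's theorem. Its Witt class is $\bigotimes\langle1,x_j\rangle-\bigotimes\langle1,d_jx_j\rangle\in I^3$. Twisting split $E_8$ by a corresponding $\mathrm{Spin}_{14}$-torsor gives a group $G$ of index $E_{8,1}^{91}$ to which (5) applies.

We have $(\lambda,d^v)=0$ for all $v$, so $\lambda\in\operatorname{Mult}(q)$. Also $k^\times\cap F^{\times2}=k^{\times2}$. By Lemma 7 it suffices to prove
$$\operatorname{Hyp}(q)\subset F^{\times2}\mathcal N .$$

Let $E/F$ be finite with $q_E$ hyperbolic. Use the henselian valuation of rank 3 on $F$. Let $\ell$ be the residue field of $E$, and $E_0=\ell F\subset E$ the maximal unramified subextension. Put $V=\{v:x^v\in\ell^\times E^{\times2}\}$. For $v\in V$, choose $c_v\in\ell^\times$ such that $c_vx^v$ is a square in $E$.

The field $E_1=E_0(\sqrt{c_vx^v}:v\in V)\subset E$ is totally ramified of degree $|V|$ over $E_0$. Its multiplicative group is generated by $E_0^\times$, squares and these square roots. By Springer's theorem, the part of $q_E$ indexed by each coset of $V$ is hyperbolic. There are three cases.

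- **$V=0$.** Every $d^v$ is a square in $\ell$, so $E\supset k'F$. Norms from $k'F$ lie in $F^{\times2}\mathcal N$.
- **$|V|\ge4$.** Every norm from $E_1$ to $E_0$ is a square.
- **$V=\{0,v\}$.** Modulo squares, the norms from $E_1$ to $E_0$ are generated by $c_vx^v$. The coset $V$ shows that $d^v\in\ell^{\times2}$, so $[\ell:k]$ is even. The other cosets show that $(c_v,d^u)=0$ over $\ell$ for all $u$. By the biquadratic lemma, $c_v$ is a square times a norm from $\ell k'$. Hence $N_{E_0/F}(c_vx^v)=N_{\ell/k}(c_v)\,(x^v)^{[\ell:k]}\in F^{\times2}\mathcal N$.

In each case $N_{E/F}(E^\times)\subset F^{\times2}\mathcal N$. This proves Theorem B. ∎

## 6. Proof of Theorem C

Put
$$k_0=\mathbb C(a,b),\quad u=\sqrt a,\quad u_0=u,\quad u_1=bu,\quad \nu_j=1-u_j^2,\quad x=\nu_0\nu_1,$$
$$k=k_0(w),\quad \delta=w^2-x,\quad \Delta_0=k_0(u),\quad \Delta=k(u),\quad L_j=\Delta\big(\sqrt{\delta u_j}\big).$$
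Each $L_j/k$ is cyclic of degree 4.

**Lemma 8.** *Neither $x$ nor $x\delta$ lies in $k^{\times2}N_{L_0/k}(L_0^\times)N_{L_1/k}(L_1^\times)$.*

*Proof.* This group consists of norms from $\Delta$. The polynomial $\delta$ stays irreducible over $\Delta_0$, so such norms have even valuation at $\delta$. This excludes $x\delta$.

Put $\mathcal P=N_{L_0/\Delta}(L_0^\times)N_{L_1/\Delta}(L_1^\times)$. This group contains $\Delta^{\times2}$ and is stable under $\operatorname{Gal}(\Delta/k)$. The element $\beta=(1-u_0)(1-u_1)$ has norm $x$. Suppose that $x$ lies in the group of the statement. By Hilbert 90, $\beta c\in\mathcal P$ for some $c\in k^\times$. We may take $c$ to be a squarefree polynomial in $k_0[w]$.

Let $p\ne\delta$ be a monic prime factor of $c$, and $r$ a monic prime factor of $p$ in $\Delta_0[w]$. The valuation of $\beta c$ at $r$ is odd, and $r$ is unramified in both fields $L_j$. So $r$ splits in some $L_j$; that is, $\delta u_j$ is a square modulo $r$. If $r=p$, taking norms shows that $a$ is a square in $k_0[w]/(p)$, which contradicts $r=p$. So $p=N_{\Delta/k}(r)$.

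The field $L_j$ is the function field of the conic $z^2=u_j(w^2-x)$ over $\Delta_0$, whose Brauer class is $(u_j,x)$. This class is nonzero: its residue along $u_{1-j}=1$ is the nonsquare $u_j$. So a point of the conic above $r$ has even degree. It is therefore linearly equivalent to a multiple of the degree-two divisor $w=\infty$. Taking the norm of the corresponding function gives $r\in\Delta_0^\times\mathcal P$. Hence $p\in k_0^\times\mathcal P$.

We also have $\delta u\in\mathcal P$. It follows that $\beta c_0u^e\in\mathcal P$ for some $c_0\in k_0^\times$ and $e\in\{0,1\}$.

Both $L_j/\Delta$ ramify at $\delta$, where the residue field is $\Delta_0(\sqrt x)$. A norm from $L_j$ is a power of $\delta u_j$ times a unit with square residue. So an element of $\mathcal P$ that is a unit at $\delta$ has residue a square times a power of $u_1/u_0=b$. We conclude that $\beta\in k_0^\times u^e\Delta_0^{\times2}$. Taking norms gives $x\in a^ek_0^{\times2}$. This is false, since $x=(1-a)(1-ab^2)$. ∎

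**The algebra with involution.** Let $F_0=k((t))$. Let $A_j$ be the symbol algebra of degree 4 over $F_0$ with generators $U,Y$ and relations
$$U^4=\delta^2u_j^2,\qquad Y^4=t^2\nu_j,\qquad YU=iUY.$$
Identify $k(U)$ with $L_j$ through $U^2=\delta u_j$. By bilinearity and the Steinberg relation, $[A_j]=(a,t)+(\delta,\nu_j)$ as a sum of quaternion classes. Since $x=w^2-\delta$, we have $(\delta,x)=0$. Thus $A_0\cong A_1$; call this algebra $D$.

The class $(\delta,\nu_0)_\Delta$ has nontrivial residue at $\delta$. So $D$ has index 4 and is a division algebra. The residue algebra of $A_j$ for the $t$-adic valuation is the quaternion division algebra $L_j\oplus L_jy$ over $\Delta$, where $y=Y^2/t$ and $y^2=\nu_j$.

The formulas
$$\sigma_j(U)=-U,\qquad \sigma_j(Y)=t(1-u_j)Y^{-1}$$
respect the relations and define an involution of $A_j$ that fixes $y$. Its symmetric elements have dimensions 2, 4 and 4 in $F_0(U)$, $F_0(U)Y^2$ and $F_0(U)Y\oplus F_0(U)Y^3$. The total is 10, so $\sigma_j$ is orthogonal.

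Let $h_0,h_1$ be hermitian forms of rank one over $(D,\sigma_0)$ with adjoint involutions $\sigma_0,\sigma_1$. Over $F=F_0((s))$, let $\sigma$ be the involution of $A=M_2(D_F)$ adjoint to $h_0\perp s\,h_1$. The skew element $\operatorname{diag}(U,U)$ has reduced norm $\delta^4a^2b^2$. So $(A,\sigma)$ has degree 8 and trivial discriminant.

We use Zassenhaus' formula for the spinor norm: $\operatorname{Sn}(\gamma)=\operatorname{Nrd}\big(\frac{1+\gamma}2\big)$ when $1+\gamma$ is invertible. It extends from split algebras to all algebras, because square classes inject into those of the function field of a Severi–Brauer variety.

**Lemma 9.** *Neither $x$ nor $x\delta$ is the spinor norm of an element of $\mathrm{SO}(A,\sigma)(F)$.*

*Proof.* The hermitian length of $(p,p')\in D_F^2$ has $s$-adic valuation $\min(2v(p),2v(p')+1)$. So any isometry $\gamma$ is integral and triangular modulo $s$. Its diagonal entries reduce to isometries $\gamma_j$ of $(A_j,\sigma_j)$. The isometry $\operatorname{diag}(\gamma_0,\gamma_1)^{-1}\gamma$ is unipotent modulo $s$, so it has trivial spinor norm.

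Each $\gamma_j$ is a $t$-adic unit. Its residue $l+l'y$ satisfies
$$l\sigma_j(l)+\nu_j\,l'\sigma_j(l')+2\sigma_j(l)\,l'y=1 .$$
The case $l=0$ would make $\nu_j$ a norm from $L_j$ to $\Delta$, which is impossible in a division algebra. So $l'=0$, and $l=z_j/\sigma_j(z_j)$ with $z_j\in L_j^\times$, by Hilbert 90. Thus $\gamma_j$ is $z_j/\sigma_j(z_j)$ times an isometry with residue 1, and the latter has trivial spinor norm.

By Zassenhaus' formula, $z/\sigma_j(z)$ has spinor norm $N_{L_j/k}(z)$ when $z+\sigma_j(z)\ne0$. Such $z$ generate $L_j^\times$. Hence $\operatorname{Sn}(\gamma)=N_{L_0/k}(z_0)N_{L_1/k}(z_1)$, and Lemma 8 applies. ∎

**A similitude over $E=F(\sqrt\delta)$.** In $A_j\otimes E$ put
$$l_j=1-U/\sqrt\delta,\qquad g_j=Yl_j^{-1}.$$
Then $\sigma_j(l_j)l_j=1-u_j$ and $\operatorname{Nrd}(l_j)=\nu_j$. So $\sigma_j(g_j)g_j=t$ and $\operatorname{Nrd}(g_j)=-t^2$. Therefore $g=\operatorname{diag}(g_0,g_1)$ is a proper similitude of $(A,\sigma)_E$ with multiplier $t$.

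Let a bar denote the conjugation of $E/F$. We have $g_j^{-1}\bar g_j=l_j/\bar l_j$ and $l_j+\bar l_j=2$. Zassenhaus' formula gives
$$\operatorname{Sn}(g^{-1}\bar g)=\nu_0\nu_1=x\quad\text{in }E^\times/E^{\times2}.\tag{6}$$

**Conclusion.** The centre $Z$ of $\mathrm{Spin}(A,\sigma)$ is $\mu_2\times\mu_2$. Choose the second factor to be the kernel of the map to $\mathrm{SO}$. For $F'\supset F$, the connecting homomorphism then has the form
$$\partial=(\text{multiplier},\theta):\mathrm{PGO}^+(A,\sigma)(F')\to H^1(F',Z)=(F'^\times/F'^{\times2})^2,$$
where $\theta$ extends the spinor norm [KMRT, §§13, 31].

By (6), $N_{E/F}\theta(g)$ becomes the class of $x$ over $E$. So it is the class of $x$ or of $x\delta$. The multiplier $t$ has square norm. Thus $N_{E/F}\partial(g)$ is $(1,x)$ or $(1,x\delta)$. A proper similitude with square multiplier is a scalar times a proper isometry. So Lemma 9 gives
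$$N_{E/F}\,\partial(g)\notin\partial\big(\mathrm{PGO}^+(A,\sigma)(F)\big).$$

Let $H=(\mathrm{Spin}(A,\sigma)\times\mathbb G_m^2)/Z$, with its projection $\mu:H\to T=\mathbb G_m^2/Z$. A point of $T(F')$ lifts to $H(F')$ exactly when its class in $H^1(F',Z)$ dies in $H^1(F',\mathrm{Spin}(A,\sigma))$, that is, when this class lies in the image of $\partial$. The map $T(F')\to H^1(F',Z)$ is onto and commutes with norms. Hence there is $h\in H(E)$ with $N_{E/F}\,\mu(h)\notin\mu(H(F))$. So the norm principle fails.

Finally, suppose that $\pi_0^{\mathbb A^1}(H)$ had transfers compatible with its group law. Tori are $\mathbb A^1$-rigid, so $\mu$ factors through this sheaf. The transfer of $[h]$ is represented by some $h'\in H(F)$. By base change, its restriction to $E$ is $[h][\bar h]$. Then $\mu(h')=N_{E/F}\,\mu(h)$, a contradiction. This proves Theorem C. ∎
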